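\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\hL}{\hat{\mathcal L}}
\newcommand{\diff}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Closed geodesics and abelian covers]{Closed geodesics and abelian covers of surfaces\\ with an arbitrary Riemannian metric}
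\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a closed orientable surface of genus at least two with any smooth Riemannian metric, and we measure a free homotopy class by the length of its shortest closed geodesic. We prove an asymptotic formula, with a Gaussian local limit law, for the number of primitive classes of bounded length in a prescribed homology class. We prove a similar formula for orbit points. There is no assumption on the curvature, and conjugate points are allowed.
The counting functions are decomposed along the characters of the deck group of an abelian cover and studied through twisted transfer operators. The H\"older regularity available in negative curvature is replaced by a consequence of planarity: the Busemann cocycle has bounded variation on the circle at infinity.
As a special case, Margulis's asymptotic formulas for closed geodesics and for the volume of balls extend to every metric on such a surface.
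\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic question in Riemannian geometry is how the closed geodesics of a compact manifold are distributed with respect to length and to topology. In negative curvature every non-trivial free homotopy class contains exactly one closed geodesic. Margulis \cite{Mar} proved that the number of primitive classes of length at most $T$ is asymptotic to $e^{hT}/(hT)$, where $h$ is the entropy, and that balls of radius $T$ in the universal cover have volume asymptotic to a multiple of $e^{hT}$.

Given a $\Z^d$-cover, one can sort the classes according to the deck transformation $\alpha\in\Z^d$ that they determine, for instance according to their homology. The resulting counting function is expected to have the form
\begin{equation}\label{eq:goal}
\cN(T,\alpha)=C\,\frac{e^{hT}}{T^{1+d/2}}\,\big(\Phi(\alpha/\sqrt T)+o(1)\big),
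\end{equation}
where $\Phi$ is a Gaussian function. For fixed $\alpha$, this was established by Phillips and Sarnak \cite{PhSa} and by Katsuda and Sunada \cite{KaSu1} in constant curvature, and by Lalley \cite{Lal}, Pollicott \cite{Pol} and Katsuda and Sunada \cite{KaSu2} in variable negative curvature. For versions uniform in $\alpha$, see \cite{BaLe,Sha}.

Less is known without negative curvature. Margulis's formula for closed geodesics was extended by Ricks \cite{Ric} to rank one spaces of non-positive curvature, and by Climenhaga, Knieper and War \cite{CKW} to surfaces without conjugate points. Further classes of manifolds without conjugate points are treated in \cite{Wu,Kni}, and orbit points and volumes in \cite{Lin,Wu}. For a general metric on a surface of higher genus, the total number of classes and the volume of balls were known only up to bounded factors \cite{Coo,CoKn,GeYa}. As far as we know, \eqref{eq:goal} with $d\geq1$ had not been proved even for all surfaces of non-positive curvature.

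In this paper we prove \eqref{eq:goal} for \emph{every} smooth Riemannian metric on a closed orientable surface of genus at least two (Theorem \ref{thm:A}). We then obtain the corresponding formula for orbit points (Theorem \ref{thm:B}). The trivial cover gives both of Margulis's formulas for every such metric (Theorem \ref{thm:C}).

We follow the scheme that Castorrini and Ravotti \cite{CaRa} use for horocycle integrals on abelian covers. A Fourier decomposition over the dual of the deck group turns the problem into the study of twisted transfer operators acting on one Banach space. A Lasota--Yorke estimate controls their resolvents, and the expansion of the leading singularity at the trivial character produces the Gaussian. In counting problems the use of characters goes back to \cite{PhSa,KaSu1}. Two obstacles stand between this scheme and our setting.

The first is the lack of hyperbolicity. The geodesic flow may have elliptic orbits, so the anisotropic spaces of \cite{CaRa} are not available. We work on the circle at infinity with the Bowen--Series map, as Lalley does in negative curvature \cite{Lal}. The metric then enters only through a weight given by Busemann functions, which in general need not be unique or continuous in the point at infinity. We show that there is a canonical choice, and that it has \emph{bounded variation}. The reason is that two paths in a disc with linked endpoints must meet. This crossing principle is classical: it underlies Morse's theory of minimal geodesics \cite{Mor}, and it is related to the positivity of the Liouville current used by Otal \cite{Ota}. From the variation of the weight we build a Banach space on which all the twisted operators are quasi-compact. Here we borrow from the theory of piecewise monotone maps \cite{HoKe,BaKe}, and we recover periodic orbits with a telescoping argument of Ruelle \cite{Rue}.

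The second obstacle is aperiodicity. Bounded variation alone does not prevent all lengths from being integers, in which case \eqref{eq:goal} would fail. We exclude this by a cross-ratio argument in the spirit of Dal'Bo \cite{Dal}. Bounded variation makes certain cross-ratios arbitrarily small, and the fact that Riemannian geodesics have no corners makes them non-zero.

\subsection{Organization of the paper}
Section \ref{sec:setting} fixes the notation and states the three theorems. In Section \ref{sec:renorm} we construct the Busemann cocycle and recall the Bowen--Series map. Section \ref{sec:operators} introduces the twisted operators and expresses the relevant generating series through their resolvents. Section \ref{sec:spectral} describes the spectrum near the critical line, and Section \ref{sec:proofs} deduces the theorems. Appendix \ref{sec:app} contains a geometric estimate needed for orbit points.

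\section{Setting and results}\label{sec:setting}

\subsection{Minimal geodesics on surfaces}
Let $S$ be a closed, connected, oriented surface of genus $g\geq2$ with a smooth Riemannian metric. Let $X$ be its universal cover, $\dist$ the lifted distance, and $\Gamma=\pi_1(S)$. The \emph{volume entropy} is
\[
h=\lim_{T\to\infty}\frac1T\log\vol B(x,T),
\]
where $B(x,T)$ is the ball in $X$. For $\gamma\in\Gamma\setminus\{1\}$, set
\[
\ell(\gamma)=\min_{x\in X}\dist(x,\gamma x).
\]
This is the length of a shortest closed geodesic in the free homotopy class defined by $\gamma$. A conjugacy class is \emph{primitive} if its elements are not proper powers. Classes are oriented, so $\gamma$ and $\gamma^{-1}$ are counted separately.

We also fix an auxiliary hyperbolic metric on $S$, obtained by gluing the sides of a regular $4g$-gon. It identifies $X$ with the Poincar\'e disc, with boundary circle $S^1$, and $\Gamma$ with a cocompact Fuchsian group. The two distances on $X$ are bi-Lipschitz equivalent. The word \emph{minimizing} always refers to $\dist$. We use two classical facts.

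\begin{enumerate}
\item[(M1)] (\cite{Mor}.) Every minimizing segment is at uniformly bounded Hausdorff distance from the hyperbolic segment with the same endpoints. Consequently, minimizing segments whose endpoints converge to two distinct points of the closed disc subconverge to a minimizing segment, ray or line joining these points, and the limit satisfies the same bound.
\item[(M2)] (\cite{Mor,FHS}.) We have $\ell(\gamma^k)=k\ell(\gamma)$ for $k\geq1$. Hence $\ell(\gamma)=\lim_k\dist(x,\gamma^kx)/k$ for every $x\in X$.
\end{enumerate}

\subsection{Abelian covers}
A $\Z^d$-cover of $S$, with $0\leq d\leq 2g$, is given by a surjective homomorphism $\gamma\mapsto[\gamma]$ from $\Gamma$ to $\Z^d$. When $d=2g$, the vector $[\gamma]$ is the homology class of $\gamma$. The characters of the deck group are parametrized by $\T^d=\R^d/\Z^d$, and we write
\[
E_\omega(\gamma)=e^{2\pi\imath\,\omega\cdot[\gamma]},\qquad\omega\in\T^d.
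\]
For $\alpha\in\Z^d$ and $x,y\in X$, define
\begin{align*}
\cN(T,\alpha)&=\#\{\text{primitive conjugacy classes }c:\ \ell(c)\leq T,\ [c]=\alpha\},\\
\cO(x,y;T,\alpha)&=\#\{\gamma\in\Gamma:\ \dist(x,\gamma y)\leq T,\ [\gamma]=\alpha\}.
\end{align*}

\begin{lemma}\label{lem:generate}
If finitely many primitive classes are discarded, the vectors $[c]$ of the remaining ones generate $\Z^d$.
\end{lemma}
\begin{proof}
An element whose homology class is indivisible is not a proper power. So the remaining classes represent all but finitely many indivisible vectors of $H_1(S,\Z)=\Z^{2g}$. If $e_i\neq e_j$ are basis vectors and $n$ is large, these include $ne_i+e_j$ and $(n+1)e_i+e_j$, whose difference is $e_i$.
\end{proof}

\subsection{The results}
For a positive definite symmetric $d\times d$ matrix $\Sigma$, put
\[
\Phi_T(\alpha)=\exp\Big(-\frac{\alpha\cdot\Sigma^{-1}\alpha}{2T}\Big).
\]
When $d=0$, both $\Phi_T$ and $\det\Sigma$ are understood to be $1$. Our main result is the following; it is proved in \S\ref{sec:proofA}.

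\begin{bigthm}\label{thm:A}
Let $S$ be a closed oriented surface of genus $g\geq2$ with an arbitrary smooth Riemannian metric, and fix a $\Z^d$-cover of $S$. There is a positive definite symmetric matrix $\Sigma$ such that, as $T\to\infty$,
\[
\cN(T,\alpha)=\frac{e^{hT}}{hT\,(2\pi T)^{d/2}\sqrt{\det\Sigma}}\,\big(\Phi_T(\alpha)+o(1)\big),
\]
uniformly in $\alpha\in\Z^d$. In particular, the number of primitive classes of length at most $T$ in any fixed homology class is asymptotic to $Ce^{hT}/T^{g+1}$, with $C>0$ independent of the homology class.
\end{bigthm}

\begin{remark}[What is counted]
If the metric has no conjugate points, all closed geodesics in a free homotopy class have the same length, and $\cN$ is the usual counting function, as in \cite{CKW}. In general a class may also contain longer closed geodesics. We do not count those, so Theorem \ref{thm:A} gives a lower bound for the number of all prime closed geodesics in a homology class.
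\end{remark}

\begin{remark}[The covariance]
The matrix $-4\pi^2\Sigma$ is the Hessian at $\omega=0$ of the leading pole of the series $\sum_c\ell(c)e^{-s\ell(c)}E_\omega(c)$; see Proposition \ref{prop:hessian}.
\end{remark}

\begin{remark}[Error terms and dimension]
We obtain no rate of convergence. A rate would require bounds on the resolvent at high frequencies, such as the Dolgopyat inequality in \cite{CaRa}, and we do not prove any for our weights. The argument also uses planarity in an essential way and says nothing about higher dimensions.
\end{remark}

The same operators count orbit points. In negative curvature this problem was studied by Pollicott and Sharp \cite{PoSh}. The proof of the next result is in \S\ref{sec:proofB}.

\begin{bigthm}\label{thm:B}
In the setting of Theorem \ref{thm:A}, for all $x,y\in X$ there is $c(x,y)>0$, independent of the cover, such that, with the same matrix $\Sigma$,
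\[
\cO(x,y;T,\alpha)=c(x,y)\,\frac{e^{hT}}{(2\pi T)^{d/2}\sqrt{\det\Sigma}}\,\big(\Phi_T(\alpha)+o(1)\big),
\]
uniformly in $\alpha\in\Z^d$.
\end{bigthm}

Finally, the case $d=0$ removes the assumption of no conjugate points from the theorem of \cite{CKW} on surfaces, and gives the growth of balls.

\begin{bigthm}\label{thm:C}
For every smooth Riemannian metric on a closed oriented surface of genus at least two, the number of primitive free homotopy classes containing a closed geodesic of length at most $T$ is asymptotic to $e^{hT}/(hT)$. Moreover, for every $x\in X$, the limit $\lim_{T\to\infty}e^{-hT}\vol B(x,T)$ exists and lies in $(0,\infty)$.
\end{bigthm}

\section{The Busemann cocycle and renormalization}\label{sec:renorm}

We orient $S^1$ once and for all. We write $\xi'\downarrow\xi$ when $\xi'$ tends to $\xi$ from the positive side, and right-continuity refers to this limit. We repeatedly use the fact that two paths in the closed disc meet whenever their endpoints are linked pairs of points of $S^1$.

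\subsection{Bounded variation}
For $x,y\in X$, let
\[
F_{x,y}(z)=\dist(x,z)-\dist(y,z).
\]
Let $F^-_{x,y}(\xi)$ and $F^+_{x,y}(\xi)$ be its lower and upper limits as $z\to\xi\in S^1$. By the triangle inequality, $F_{x,y}$ is non-decreasing along minimizing segments issued from $x$, and non-increasing along those issued from $y$. Together with (M1), this gives the following for every $t\in\R$.
\begin{enumerate}
\item[(F1)] The sets $\{F_{x,y}<t\}$ and $\{F_{x,y}>t\}$ are path connected (or empty).
\item[(F2)] If $F^-_{x,y}(\xi)<t$, some minimizing ray from $x$ to $\xi$ lies in $\{F_{x,y}<t\}$. If $F^+_{x,y}(\xi)>t$, some minimizing ray from $y$ to $\xi$ lies in $\{F_{x,y}>t\}$.
\end{enumerate}

\begin{proposition}[Busemann cocycle]\label{prop:busemann}
There are real numbers $\beta_\xi(x,y)$, for $\xi\in S^1$ and $x,y\in X$, such that:
\begin{enumerate}
\item[(i)] $\beta_\xi(x,y)=\lim_nF_{x,y}(z_n)$ for some sequence $z_n\to\xi$;
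\item[(ii)] $\beta_\xi(x,y)+\beta_\xi(y,z)=\beta_\xi(x,z)$, and $\beta_{\gamma\xi}(\gamma x,\gamma y)=\beta_\xi(x,y)$ for all $\gamma\in\Gamma$;
\item[(iii)] $\xi\mapsto\beta_\xi(x,y)$ is right-continuous, with total variation at most $4\dist(x,y)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $F=F_{x,y}$. There cannot be a number $t$ and distinct points $\xi_1,\xi_2,\xi_3,\xi_4$ in cyclic order with
\begin{equation}\label{eq:alternate}
\max\{F^-(\xi_1),F^-(\xi_3)\}<t<\min\{F^+(\xi_2),F^+(\xi_4)\}.
\end{equation}
Indeed, (F2) would give a path from $\xi_1$ to $\xi_3$ through $x$ inside $\{F<t\}$, and a path from $\xi_2$ to $\xi_4$ through $y$ inside $\{F>t\}$. These paths would be disjoint and have linked endpoints.

This has two consequences. First, for each $t$ at most three points satisfy $F^-(\xi)<t<F^+(\xi)$. Taking $t$ rational, we see that $F^-=F^+$ outside a countable set. Second, consider the values of $F^+$ along a finite cyclically ordered subset of $S^1$. This cyclic sequence crosses each level $t$ that is not one of its terms at most twice. Since $|F|\leq\dist(x,y)$, integration in $t$ shows that the total variation of $F^+$ is at most $4\dist(x,y)$.

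We can therefore define $\beta_\xi(x,y)=\lim_{\xi'\downarrow\xi}F^+_{x,y}(\xi')$, and (iii) holds. A diagonal argument gives (i). For the cocycle identity, let $\xi'\downarrow\xi$ outside the countable sets associated with $(x,y)$, $(y,z)$ and $(x,z)$. Equivariance holds because $\Gamma$ preserves the orientation of $S^1$.
\end{proof}

The next lemma is the only place where we use that geodesics have no corners and do not branch.

\begin{lemma}[Strict crossing]\label{lem:strict}
Let $\eta,\eta',\xi,\xi'\in S^1$ be distinct, with $\xi$ and $\xi'$ in the same component of $S^1\setminus\{\eta,\eta'\}$. If $y_n\to\eta$ and $y_n'\to\eta'$ are sequences in $X$, then
\[
\liminf_{n\to\infty}\big|\beta_{\xi'}(y_n,y_n')-\beta_\xi(y_n,y_n')\big|>0.
\]
\end{lemma}
\begin{proof}
After possibly exchanging $\xi$ and $\xi'$, the pairs $\{\eta,\xi'\}$ and $\{\eta',\xi\}$ are linked. Pass to a subsequence that realizes the lower limit. By Proposition \ref{prop:busemann}(i), there are $z_n\to\xi$ and $z_n'\to\xi'$ such that the difference in the statement equals $\Delta_n+o(1)$, where
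\[
\Delta_n=\dist(y_n,z_n')+\dist(y_n',z_n)-\dist(y_n,z_n)-\dist(y_n',z_n').
\]
Let $u_n$ and $v_n$ be unit speed minimizing segments from $y_n$ to $z_n'$ and from $y_n'$ to $z_n$. By (M1), along a further subsequence and after shifting the parameters, they converge to geodesics $u$ from $\eta$ to $\xi'$ and $v$ from $\eta'$ to $\xi$. These meet, and we may assume $u(0)=v(0)$. They have different endpoints, so $\dot u(0)\neq\dot v(0)$. A path with a corner is not minimizing, hence $\dist(u(-1),v(1))<2$ and $\dist(v(-1),u(1))<2$.

Now join $y_n$ to $z_n$ through $u_n(-1)$ and $v_n(1)$, and join $y_n'$ to $z_n'$ through $v_n(-1)$ and $u_n(1)$. This gives
\[
\Delta_n\geq4-\dist(u_n(-1),v_n(1))-\dist(v_n(-1),u_n(1)),
\]
and the right-hand side has a positive limit.
\end{proof}

\subsection{The Bowen--Series map}
Suppose that $S^1$ is partitioned into finitely many half-open arcs $I_a=[p_a,q_a)$, $a\in\cA$. Suppose also that $f\colon S^1\to S^1$ coincides on each $I_a$ with some $\gamma_a^{-1}\in\Gamma$. Write $a\to b$ if $I_b\subset f(I_a)$. By a \emph{word} we always mean a sequence $w=a_0\cdots a_{n-1}$ with $n\geq1$ and $a_k\to a_{k+1}$ for all $k$. We set
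\[
|w|=n,\qquad\gamma_w=\gamma_{a_0}\cdots\gamma_{a_{n-1}},\qquad I_w=\bigcap_{k<n}f^{-k}I_{a_k},\qquad D_w=f(I_{a_{n-1}}).
\]
The \emph{label} of $w$ is the sequence $(\gamma_{a_0},\dots,\gamma_{a_{n-1}})$. The following classical result involves only the auxiliary hyperbolic metric.

\begin{proposition}[Bowen and Series \cite{BoSe}, Series \cite{Ser1,Ser2}]\label{prop:BS}
The arcs $I_a$ and the elements $\gamma_a$ can be chosen so that the following hold.
\begin{enumerate}
\item[(B1)] Each $f(I_a)$ is a union of arcs $I_b$, and the relation $a\to b$ is irreducible.
\item[(B2)] There are $c>0$ and $\vartheta>1$ such that $|(f^n)'|\geq c\vartheta^n$ for all $n\geq0$.
\item[(B3)] To a periodic orbit of $f$, whose itinerary over one minimal period is $w$, associate the conjugacy class of $\gamma_w$. With finitely many exceptions on either side, this is a bijection between periodic orbits and primitive conjugacy classes of $\Gamma$.
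\item[(B4)] The map $w\mapsto\gamma_w$ sends the set of words onto $\Gamma\setminus\{1\}$, and two words with the same image have the same label.
\end{enumerate}
\end{proposition}

Property (B4) is needed only for orbit points. By (B1), the \emph{cylinders} $I_w$ with $|w|=n$ are half-open arcs that partition $S^1$, and $\gamma_w\colon D_w\to I_w$ is the inverse of $f^n|_{I_w}$. By (B2), their lengths are $O(\vartheta^{-n})$.

Fix a base point $o\in X$. For $\xi\in I_a$, define
\[
\tau(\xi)=\beta_\xi(o,\gamma_ao),\qquad\psi(\xi)=[\gamma_a],
\]
and write $\tau_n=\sum_{k<n}\tau\circ f^k$. By Proposition \ref{prop:busemann}, $\tau$ is right-continuous and has bounded variation, and
\begin{equation}\label{eq:taun}
\tau_n(\xi)=\beta_\xi(o,\gamma_wo)\qquad\text{for }\xi\in I_w,\ |w|=n.
\end{equation}

\begin{lemma}\label{lem:distortion}
There are $c_0,C>0$ such that, for $|w|=n$ and $\xi\in I_w$, the point $\gamma_wo$ is within hyperbolic distance $C$ of the hyperbolic ray $[o,\xi)$, and
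\[
c_0n-C\leq\dist(o,\gamma_wo)-C\leq\tau_n(\xi)\leq\dist(o,\gamma_wo)+C\leq Cn+C.
\]
If in addition $f^n\xi=\xi$, then $\xi$ is the attracting fixed point of $\gamma_w$ and $\tau_n(\xi)=\ell(\gamma_w)$.
\end{lemma}
\begin{proof}
Use the upper half-plane model with $\xi$ at infinity. Write $x_k+\imath y_k$ for the point $\gamma_{a_0}\cdots\gamma_{a_{k-1}}o$, for $0\leq k\leq n$. For $j<k$, the ratio $y_k/y_j$ is comparable to $|(f^{k-j})'(f^j\xi)|$, so it is at least a constant times $\vartheta^{k-j}$. Consecutive points are at bounded distance, so $|x_{k+1}-x_k|\leq Cy_k$. Summing gives $|x_n-x_0|\leq Cy_n$. Thus $\gamma_wo$ is at bounded distance from the vertical ray above $o$, and its distance from $o$ is comparable to $n$, up to an additive constant.

By (M1), minimizing segments from $o$ to points close to $\xi$ pass within a bounded distance of $\gamma_wo$. Hence \eqref{eq:taun} and Proposition \ref{prop:busemann}(i) give $\tau_n(\xi)=\dist(o,\gamma_wo)+O(1)$. This proves the inequalities, for a suitable choice of constants.

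If $f^n\xi=\xi$, then $\xi$ is attracting for $\gamma_w$ by (B2). Also $k\tau_n(\xi)=\tau_{kn}(\xi)=\dist(o,\gamma_w^ko)+O(1)$, and we conclude by (M2).
\end{proof}

\section{Twisted transfer operators}\label{sec:operators}

\subsection{Fourier decomposition}
Fix $y\in X$. The Fourier transforms in $\alpha$ of our two counting problems are encoded by the series
\[
Z(s,\omega)=\sum_{c\text{ primitive}}\ell(c)\,e^{-s\ell(c)}E_\omega(c),\qquad
Y(s,\omega)=\sum_{\gamma\in\Gamma}e^{-s\dist(o,\gamma y)}E_\omega(\gamma).
\]
Multiplying by $e^{-2\pi\imath\,\omega\cdot\alpha}$ and integrating over $\T^d$ selects the terms that correspond to $\alpha$.

Let $G=e^{-s\tau+2\pi\imath\,\omega\cdot\psi}$ and $G_n=\prod_{k<n}G\circ f^k$. For a word $w$ of length $n$ and a bounded function $\varphi$ on $S^1$, define
\[
\cL_w\varphi=\mathbf 1_{D_w}\cdot(G_n\varphi)\circ\gamma_w,\qquad\cL=\cL_{s,\omega}=\sum_{a\in\cA}\cL_a.
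\]
Then
\begin{equation}\label{eq:branches}
\cL^n=\sum_{|w|=n}\cL_w,\qquad\cL\,\cL_w=\sum_{b}\cL_{wb},
\end{equation}
where the last sum runs over the letters that can follow $w$.

\begin{remark}[Constants]
The letter $C$ denotes positive constants, which may change from line to line. They may depend on the metric, the cover, $o$ and $y$, and on $s$ in a locally bounded way. They never depend on $\omega\in\T^d$, on $n$ or on the words.
\end{remark}

For real $s\geq0$, the sequence $\|\cL_{s,0}^n1\|_\infty$ is submultiplicative. Put
\begin{equation}\label{eq:pressure}
P(s)=\lim_n\frac1n\log\|\cL_{s,0}^n1\|_\infty=\inf_n\frac1n\log\|\cL_{s,0}^n1\|_\infty.
\end{equation}
By Lemma \ref{lem:distortion}, the three quantities
\begin{equation}\label{eq:comparable}
\|\cL^n_{s,0}1\|_\infty,\qquad\sum_{a\in\cA}\cL^n_{s,0}1(p_a),\qquad\sum_{|w|=n}e^{-s\dist(o,\gamma_wo)}
\end{equation}
are comparable, uniformly in $n$. The same lemma gives $c_0(s'-s)\leq P(s)-P(s')\leq C(s'-s)$ for $s<s'$. Since the cylinders of length $n$ cover $S^1$, we have $P(0)\geq\log\vartheta>0$. Therefore $P$ has a unique zero, and it is positive. \emph{From now on $h$ denotes this zero.} We check in \S\ref{sec:proofB} that it is the volume entropy.

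\subsection{A Banach space adapted to the metric}
Set $\kappa=e^{-c_0h/4}\in(0,1)$. By Lemma \ref{lem:distortion},
\begin{equation}\label{eq:small}
\|G_n\|_\infty\leq C\kappa^{2n}\qquad\text{for }\re s\geq h/2.
\end{equation}
Let $\sigma_0$ be the total variation measure of $\tau$. It is a finite measure on $S^1$, possibly with atoms, and $|\tau(\xi')-\tau(\xi)|\leq\sigma_0((\xi,\xi'])$. Define the finite measure
\[
\sigma=\sum_{n\geq0}\kappa^nf^n_*\sigma_0.
\]
Clearly $f_*^n\sigma\leq\kappa^{-n}\sigma$. Thus, for every Borel set $A$ contained in one arc $I_b$,
\begin{equation}\label{eq:average}
\sum_{|w|=n,\ I_b\subset D_w}\sigma(\gamma_wA)\leq\kappa^{-n}\sigma(A).
\end{equation}

For $\varphi\colon S^1\to\mathbb C$, let $|\varphi|_\sigma$ be the smallest $L\in[0,\infty]$ such that
\[
|\varphi(\xi')-\varphi(\xi)|\leq L\,\sigma((\xi,\xi'])\qquad\text{whenever }\xi<\xi'\text{ lie in the same arc }I_b.
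\]
Let $\cB$ be the space of functions for which $\|\varphi\|=\|\varphi\|_\infty+|\varphi|_\sigma$ is finite. It is a Banach algebra. Its elements are right-continuous, and it contains $\tau$ and the components of $\psi$. Since $G$ is an entire $\cB$-valued function of $(s,\omega)\in\mathbb C\times\mathbb C^d$, the operators $\cL_w$ and $\cL$ are bounded on $\cB$ and entire in $(s,\omega)$.

\subsection{A Lasota--Yorke estimate}
The inverse branches of $f$ need not contract $\sigma$. However, their total effect is controlled by \eqref{eq:average}, and this is compensated by \eqref{eq:small}.

\begin{lemma}\label{lem:LY}
Let $\re s\geq h/2$, $\omega\in\T^d$ and $k,\varphi\in\cB$. For every word $w$ of length $n$,
\begin{equation}\label{eq:LY1}
\|\cL_wk\|\leq C\kappa^n\|k\|.
\end{equation}
Moreover, for any choice of points $x_w\in I_w$,
\begin{equation}\label{eq:LY2}
\Big\|\cL^n(k\varphi)-\sum_{|w|=n}\varphi(x_w)\,\cL_wk\Big\|\leq C\kappa^n\|k\|\,\|\varphi\|.
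\end{equation}
\end{lemma}
\begin{proof}
Let $\xi<\xi'$ be points of $I_b\subset D_w$, and let $A=(\xi,\xi']$. Applying \eqref{eq:average} to each suffix of $w$, we get
\[
|\tau_n(\gamma_w\xi')-\tau_n(\gamma_w\xi)|\leq\sum_{j=1}^n\kappa^{-j}\sigma(A)\leq C\kappa^{-n}\sigma(A).
\]
Similarly, $|k(\gamma_w\xi')-k(\gamma_w\xi)|\leq\kappa^{-n}|k|_\sigma\,\sigma(A)$. The factor of $G_n$ that contains $\omega$ is constant on $I_w$ and has modulus one. So \eqref{eq:small} yields $\|\cL_wk\|_\infty\leq C\kappa^{2n}\|k\|$ and $|\cL_wk|_\sigma\leq C\kappa^n\|k\|$. This proves \eqref{eq:LY1}.

The function in \eqref{eq:LY2} is $\sum_w\cL_wk\cdot(\varphi\circ\gamma_w-\varphi(x_w))$. On $D_w$, the second factor is bounded by $|\varphi|_\sigma\,\sigma(I_w)$, and $\sum_w\sigma(I_w)=\sigma(S^1)$. This bounds the supremum norm. The increment between $\xi$ and $\xi'$ is at most
\[
\sum_{|w|=n,\ I_b\subset D_w}\Big(|\cL_wk|_\sigma\,\sigma(A)\,\sigma(I_w)+\|\cL_wk\|_\infty\,\sigma(\gamma_wA)\Big)|\varphi|_\sigma.
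\]
By \eqref{eq:average}, this is at most $C\kappa^n\|k\|\,\|\varphi\|\,\sigma(A)$.
\end{proof}

Taking $k=1$, we see that $\cL^n$ is within $C\kappa^n$ of an operator of finite rank. By Nussbaum's formula \cite{Nus}, the essential spectral radius of $\cL$ on $\cB$ is at most $\kappa$. So the spectrum outside the disc of radius $\kappa$ consists of isolated eigenvalues of finite multiplicity. Eigenfunctions are bounded, hence
\begin{equation}\label{eq:radius}
\text{the spectral radius of }\cL_{s,\omega}\text{ on }\cB\text{ is at most }\max\{\kappa,e^{P(\re s)}\}.
\end{equation}
In particular, $(1-\cL)^{-1}=\sum_{n\geq0}\cL^n$ for $\re s>h$.

\subsection{The generating series and the resolvent}
We call a function of $(s,\omega)$, with values in a Banach space, \emph{harmless} if it is continuous on $\{\re s>h/2\}\times\T^d$ and holomorphic in $s$.

\begin{proposition}\label{prop:series}
Let $M$ be either $Z$ or $Y$. The series $M$ converges absolutely for $\re s>h$, and there
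\begin{equation}\label{eq:series}
M(s,\omega)=\Xi_{s,\omega}\big((1-\cL_{s,\omega})^{-1}\big)+H(s,\omega).
\end{equation}
Here $H$ is a harmless function, and $\Xi$ is a harmless family of bounded linear functionals on the space of bounded operators on $\cB$.

For $M=Z$, the following also holds. If $\varphi\in\cB$ and $\nu\in\cB'$ satisfy $\nu\circ\cL_{s,\omega}=\nu$, then the operator $\Pi=\nu(\cdot)\varphi$ satisfies $\Xi_{s,\omega}(\Pi)=\nu(\tau\varphi)$.
\end{proposition}

\begin{proof}[Proof for $M=Z$]
By Lemma \ref{lem:distortion},
\begin{equation}\label{eq:fix}
\sum_{n\geq1}\ \sum_{f^n\xi=\xi}\tau(\xi)G_n(\xi)=\sum_{p}\sum_{k\geq1}\ell(\gamma_p)\,e^{-ks\ell(\gamma_p)}E_\omega(\gamma_p)^k,
\end{equation}
where $p$ runs over the periodic orbits and $\gamma_p$ is the element associated with $p$ in (B3). By (B2), each cylinder of length $n$ contains at most one fixed point of $f^n$. So both sides converge absolutely for $\re s>h$, by \eqref{eq:comparable}. It follows that the terms with $k\geq2$ add up to a harmless function. By (B3), \eqref{eq:fix} equals $Z$ up to a harmless function.

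For $|w|=n$, let $x_w$ be the fixed point of $f^n$ in $I_w$ if there is one, and any point of $I_w$ otherwise. Set
\[
Z_n=\sum_{|w|=n}(\cL_w\tau)(x_w).
\]
A word $w$ with first letter $a$ contributes to $Z_n$ only if $I_a\subset D_w$. In that case $\gamma_w$ maps the closure of $I_a$ into itself and has a fixed point there. If this point lies in $I_a$, it is $x_w$, and the contribution is $\tau(x_w)G_n(x_w)$. Otherwise it is $q_a$, and $I_w$ contains all the points of $I_a$ near $q_a$; for given $a$ and $n$ at most one word has this property. So $Z_n$ differs from the $n$-th term on the left of \eqref{eq:fix} by at most $\#\cA$ terms of size $O(\kappa^{2n})$. Hence $Z-\sum_nZ_n$ is harmless.

For a bounded operator $A$ on $\cB$, define
\[
T_m(A)=\sum_{|w|=m}(A\cL_w\tau)(x_w),\qquad\Xi_1=T_1,\qquad\Xi_m(A)=T_m(A)-T_{m-1}(A\cL)\quad(m\geq2).
\]
Let $w^-$ denote $w$ with its last letter removed. By \eqref{eq:branches}, for $m\geq2$,
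\[
\Xi_m(A)=\sum_{|w|=m}\big((A\cL_w\tau)(x_w)-(A\cL_w\tau)(x_{w^-})\big).
\]
Both $x_w$ and $x_{w^-}$ lie in $I_{w^-}$. Thus \eqref{eq:LY1} gives
\[
|\Xi_m(A)|\leq C\kappa^m\|A\|\sum_{|w|=m}\sigma(I_{w^-})\leq C\kappa^m\|A\|,
\]
and $\Xi=\sum_m\Xi_m$ is harmless. The sum $\sum_{m=1}^n\Xi_m(\cL^{n-m})$ telescopes to $T_n(\mathrm{Id})=Z_n$. Summing over $n$ proves \eqref{eq:series}.

Finally, if $\nu\circ\cL=\nu$, then $\Pi\cL=\Pi$. Telescoping again and using \eqref{eq:LY2}, we find
\[
\sum_{m=1}^n\Xi_m(\Pi)=T_n(\Pi)=\nu\Big(\sum_{|w|=n}\varphi(x_w)\cL_w\tau\Big)=\nu(\cL^n(\tau\varphi))+O(\kappa^n)=\nu(\tau\varphi)+O(\kappa^n).\qedhere
\]
\end{proof}

\begin{proof}[Proof for $M=Y$]
For a word $w$, set
\[
\rho(w)=\frac1{\#\{w':\gamma_{w'}=\gamma_w\}},\qquad W(w)=\rho(w)\,e^{-s\dist(o,\gamma_wy)}E_\omega(\gamma_w).
\]
By (B4), a word is determined by $\gamma_w$ and its last letter, because $\gamma_aI_b\subset I_a$ when $a\to b$. Hence $\rho\geq1/\#\cA$. Also by (B4), $Y=e^{-s\dist(o,y)}+\sum_wW(w)$. This series converges absolutely for $\re s>h$, by \eqref{eq:comparable}.

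Define points $\xi_w\in I_w$ recursively by $\xi_a=p_a$ and $\xi_{aw}=\gamma_a\xi_w$. Put
\[
\varepsilon(a)=W(a),\qquad\varepsilon(aw)=W(aw)-G(\xi_{aw})W(w).
\]
We have $\dist(o,\gamma_{aw}y)-\dist(o,\gamma_wy)=F_{o,\gamma_ao}(\gamma_{aw}y)$. So, for $\re s\geq h/2$ and $|w|=n$,
\[
|\varepsilon(aw)|\leq C\kappa^{2n}\Big(|\rho(aw)-\rho(w)|+|F_{o,\gamma_ao}(\gamma_{aw}y)-\tau(\xi_{aw})|\Big).
\]
By Proposition \ref{prop:app} in the appendix, the sum of these bounds over all words $aw$ of length $n+1$ is at most $Cn\kappa^{2n}$. Therefore
\[
\Xi(A)=\sum_w\varepsilon(w)\,(A1)(\xi_w)
\]
defines a harmless family.

By induction, $W(w)$ is the sum of $G_{|w'|}(\gamma_{w'}\xi_{w''})\,\varepsilon(w'')$ over all splittings $w=w'w''$, where the prefix $w'$ may be empty and $G_0=1$. For fixed $w''$, the sum of $G_n(\gamma_{w'}\xi_{w''})$ over the possible prefixes of length $n$ is $\cL^n1(\xi_{w''})$. Hence $\sum_wW(w)=\Xi((1-\cL)^{-1})$ for $\re s>h$.
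\end{proof}

\section{The spectral picture}\label{sec:spectral}

\subsection{The untwisted operator}
In this subsection $\cL=\cL_{h,0}$. We first observe that
\begin{equation}\label{eq:irr}
\varphi\in\cB,\quad\varphi\geq0,\quad\varphi\not\equiv0\qquad\Longrightarrow\qquad\inf\sum_{n\leq N}\cL^n\varphi>0\ \text{ for some }N.
\end{equation}
Indeed, by right-continuity, $\varphi$ is bounded below by a positive constant on some arc, hence on some cylinder $I_w$. By (B1), for each $b$ we can extend $w$ to a word $w'$ with $I_b\subset D_{w'}$. Then $\cL^{|w'|}\varphi\geq\cL_{w'}\varphi$, which is bounded below by a positive constant on $I_b$.

\begin{proposition}\label{prop:PF}
The number $1$ is an algebraically simple eigenvalue of $\cL_{h,0}$, with an eigenfunction $\varphi_0$ such that $\inf\varphi_0>0$. Let $\hL\varphi=\varphi_0^{-1}\cL_{h,0}(\varphi_0\varphi)$, and let $\mu\in\cB'$ be the functional with $\mu\circ\hL=\mu$ and $\mu(1)=1$. Then $\mu(\varphi)>0$ for every non-zero $\varphi\geq0$ in $\cB$, and $\mu(\tau)>0$.
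\end{proposition}
\begin{proof}
By \eqref{eq:radius}, $(t-\cL)^{-1}1=\sum_nt^{-n-1}\cL^n1\geq0$ for $t>1$. By \eqref{eq:pressure} and \eqref{eq:comparable}, this function is unbounded as $t\downarrow1$. Since $\kappa<1$, it has a pole at $t=1$, of some order $m\geq1$. The limit $\varphi_0$ of $(t-1)^m(t-\cL)^{-1}1$ is non-negative, non-zero and fixed by $\cL$. By \eqref{eq:irr}, $\inf\varphi_0>0$.

The operator $\hL$ is positive and fixes $1$, so it does not increase the supremum norm. This rules out a Jordan block at $1$. If $v$ is real and $\hL v=v$, then \eqref{eq:irr}, applied to $\varphi_0(v-\inf v)$, shows that $v$ is constant. So the eigenvalue is simple.

Consequently $\mu(\varphi)=\lim_{t\downarrow1}(t-1)(t-\hL)^{-1}\varphi$, which shows that $\mu$ is a positive functional. Strict positivity follows from \eqref{eq:irr} and $\mu\circ\hL=\mu$. Finally, $\sum_{k=1}^n\hL^k\tau=\hL^n\tau_n\geq c_0n-C$. Applying $\mu$ and letting $n\to\infty$ gives $\mu(\tau)\geq c_0$.
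\end{proof}

\subsection{Aperiodicity}

\begin{proposition}\label{prop:aperiodic}
If $t\in\R$, $\omega\in\T^d$ and $(t,\omega)\neq(0,0)$, then $1-\cL_{h+\imath t,\omega}$ is invertible on $\cB$.
\end{proposition}
\begin{proof}
Suppose that it is not invertible. Then $1$ is an eigenvalue, so there is a non-zero $v\in\cB$ with
\[
v=\hL\big(e^{-\imath t\tau+2\pi\imath\,\omega\cdot\psi}v\big).
\]
The function $\hL|v|-|v|$ is non-negative and is annihilated by $\mu$, so it vanishes. Hence $|v|$ is constant, and we may assume $|v|=1$. Each value of $v$ is then a convex combination, with positive coefficients, of numbers of modulus one. These numbers must all be equal, which means that
\begin{equation}\label{eq:cobound}
e^{-\imath t\tau+2\pi\imath\,\omega\cdot\psi}\,v=v\circ f\qquad\text{at every point of }S^1.
\end{equation}

\emph{Step I (Two periodic points).} By (B3), some arc $I_b$ contains two distinct periodic points. Let $w,w'$ be their itineraries over one period, and let $\gamma=\gamma_w$ and $\gamma'=\gamma_{w'}$. Both elements map $I_b$ into itself, and their attracting fixed points are distinct. In a discrete group, two hyperbolic elements that share one fixed point share both. So the repelling fixed points $\eta$ and $\eta'$ of $\gamma$ and $\gamma'$ are distinct too.

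Choose $\xi\in I_b$ different from these four fixed points, and let $A=(\xi,\xi']\subset I_b$. If $\xi'$ is close enough to $\xi$, then $A$ avoids the fixed points, the arcs $\gamma^jA$, $j\geq0$, are pairwise disjoint, and so are the arcs $\gamma'^jA$.

\emph{Step II (Small cross-ratios).} Let $n=|w|$. By \eqref{eq:taun} and equivariance, for every $\zeta\in I_b$,
\[
\tau_{kn}(\gamma^k\zeta)=\beta_\zeta(\gamma^{-k}o,o)=\sum_{j=1}^k\beta_{\gamma^j\zeta}(o,\gamma o).
\]
Let $\sigma_\gamma$ be the total variation measure of $\zeta\mapsto\beta_\zeta(o,\gamma o)$. Since the arcs $\gamma^jA$ are disjoint, the limit
\[
\Delta_\gamma(\xi')=\lim_{k\to\infty}\big(\beta_{\xi'}(\gamma^{-k}o,o)-\beta_\xi(\gamma^{-k}o,o)\big)
\]
exists, and $|\Delta_\gamma(\xi')|\leq\sigma_\gamma\big(\bigcup_{j\geq1}\gamma^jA\big)$. These unions decrease to the empty set as $\xi'\downarrow\xi$. Hence $\Delta_\gamma(\xi')\to0$.

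By disjointness again, $|v(\gamma^k\xi')-v(\gamma^k\xi)|\leq|v|_\sigma\,\sigma(\gamma^kA)\to0$ as $k\to\infty$. Iterate \eqref{eq:cobound} $kn$ times, starting from $\gamma^k\xi'$ and from $\gamma^k\xi$, and divide the two identities. The factors $E_\omega(\gamma)^k$ cancel, and in the limit we obtain
\[
e^{-\imath t\Delta_\gamma(\xi')}=v(\xi')/v(\xi).
\]
The same holds for $\gamma'$. So $\Delta=\Delta_\gamma-\Delta_{\gamma'}$ satisfies $t\Delta(\xi')\in2\pi\Z$, and $\Delta(\xi')\to0$ as $\xi'\downarrow\xi$.

\emph{Step III (Conclusion).} By the cocycle identity,
\[
\Delta(\xi')=\lim_{k\to\infty}\big(\beta_{\xi'}(\gamma^{-k}o,\gamma'^{-k}o)-\beta_\xi(\gamma^{-k}o,\gamma'^{-k}o)\big).
\]
Since $\gamma^{-k}o\to\eta$ and $\gamma'^{-k}o\to\eta'$, Lemma \ref{lem:strict} shows that $\Delta(\xi')\neq0$. Together with Step II, this forces $t=0$. Now \eqref{eq:cobound} gives $E_\omega(\gamma_p)=1$ for every periodic orbit $p$. By (B3) and Lemma \ref{lem:generate}, $\omega=0$.
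\end{proof}

\subsection{The leading pole}
By Proposition \ref{prop:PF} and analytic perturbation theory \cite{Kat}, for $(s,\omega)$ in a complex neighbourhood of $(h,0)$ we have
\[
(1-\cL_{s,\omega})^{-1}=\frac{\Pi_{s,\omega}}{1-\lambda(s,\omega)}+Q_{s,\omega}.
\]
Here $\lambda$ is a simple eigenvalue with $\lambda(h,0)=1$, $\Pi$ is its eigenprojection, and $\lambda$, $\Pi$ and $Q$ are holomorphic. Write $\Pi=\nu(\cdot)\varphi$ with $\nu(\varphi)=1$. Since $\partial_s\cL=-\cL(\tau\,\cdot)$,
\begin{equation}\label{eq:dlambda}
\partial_s\lambda=-\lambda\,\nu(\tau\varphi).
\end{equation}
At $(h,0)$ this equals $-\mu(\tau)\neq0$. By the implicit function theorem, there are $\delta\in(0,h/4)$, an open ball $U$ centred at $0\in\T^d$, and an analytic function $s(\omega)$ on a neighbourhood of $\overline U$, with the following property. For $\omega\in\overline U$ we have $|s(\omega)-h|<\delta/2$, and on the disc $|s-h|<2\delta$ the function $1-\lambda(s,\omega)$ is $s-s(\omega)$ times a non-vanishing holomorphic function.

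\begin{proposition}\label{prop:pole}
Let $M$ be $Z$ or $Y$. For $\omega\in\overline U$, the function $M(\cdot,\omega)$ extends meromorphically to $|s-h|<2\delta$, with at most a simple pole at $s(\omega)$. The residue $r(\omega)$ is continuous. For every $B>0$, each derivative in $s$, of any order $j\geq 0$, of
\begin{equation}\label{eq:remainder}
M(s,\omega)-\mathbf 1_U(\omega)\,\frac{r(\omega)}{s-s(\omega)}
\end{equation}
is bounded on $\{h<\re s\leq h+1,\ |\im s|\leq B\}\times\T^d$. For $M=Z$ we have $r\equiv1$, and for $M=Y$ we have $r(0)>0$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:series}, $(s-s(\omega))M(s,\omega)$ is continuous on $\{|s-h|<2\delta\}\times\overline U$ and holomorphic in $s$. This gives the continuation and the continuity of $r$. Cauchy's estimates then bound the derivatives of \eqref{eq:remainder} for $|s-h|\leq\delta$ and $\omega\in U$.

The rest of the region lies in a compact subset of $\{\re s\geq h\}\times\T^d$ that does not contain $(h,0)$. There $1-\cL_{s,\omega}$ is invertible, by \eqref{eq:radius} and Proposition \ref{prop:aperiodic}. So the derivatives of $M$ are bounded there. The same is true of the subtracted term, since $|s-s(\omega)|\geq\delta/2$ when $\omega\in U$ and $|s-h|\geq\delta$.

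The residue is $-\Xi(\Pi)/\partial_s\lambda$, evaluated at $(s(\omega),\omega)$. For $M=Z$ it equals $1$, by \eqref{eq:dlambda} and the last assertion of Proposition \ref{prop:series}. For $M=Y$ and real $s\downarrow h$, we use $\rho\geq1/\#\cA$, \eqref{eq:comparable} and \eqref{eq:pressure} to get
\[
Y(s,0)\geq C^{-1}\sum_{n\geq1}e^{nP(s)}\geq\frac{C^{-1}}{s-h}.
\]
Hence $r(0)>0$.
\end{proof}

\begin{proposition}\label{prop:hessian}
The function $s(\omega)$ is real and even on $U$, and
\[
s(\omega)=h-2\pi^2\,\omega\cdot\Sigma\omega+O(|\omega|^4)
\]
for a positive definite symmetric matrix $\Sigma$.
\end{proposition}
\begin{proof}
Inversion preserves the length of a class and changes the sign of $[c]$. Thus $Z(s,-\omega)=Z(s,\omega)$. Also $\overline{Z(s,\omega)}=Z(\bar s,-\omega)$. Since $s(\omega)$ is the only pole of $Z(\cdot,\omega)$ in the disc, $s(\omega)=s(-\omega)=\overline{s(\omega)}$. This gives the expansion, with $\Sigma$ real and symmetric.

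Fix a non-zero $e\in\R^d$, and put $q=e\cdot\Sigma e$ and $\psi_e=e\cdot\psi$. For small real $\epsilon$ there is an analytic curve $v_\epsilon\in\cB$, with $v_0=1$ and $\mu(v_\epsilon)=1$, such that
\[
\hL\big(e^{-(s(\epsilon e)-h)\tau+2\pi\imath\epsilon\psi_e}\,v_\epsilon\big)=v_\epsilon.
\]
Write $v_\epsilon=1+2\pi\imath\epsilon u+\epsilon^2u_2+O(\epsilon^3)$. The terms of first order give $\hL(\psi_e+u)=u$. So $\im u$ is fixed by $\hL$, hence constant, and it is zero because $\mu(u)=0$. The terms of second order give
\[
\hL\big(2\pi^2q\tau-2\pi^2\psi_e^2-4\pi^2\psi_eu+u_2\big)=u_2.
\]
Applying $\mu$, we obtain
\[
q\,\mu(\tau)=\mu\big((\psi_e+u)^2-u^2\big)=\mu(V),\qquad V=\hL\big((\psi_e+u)^2\big)-\big(\hL(\psi_e+u)\big)^2.
\]
The function $V\in\cB$ is a variance at each point, so $V\geq0$ and $q\geq0$. If $q=0$, then $V\equiv0$ by Proposition \ref{prop:PF}, and so $\psi_e+u=u\circ f$ everywhere. Summing along periodic orbits and using (B3) and Lemma \ref{lem:generate}, we get $e=0$, a contradiction.
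\end{proof}

After shrinking $U$, we may assume that $s(\omega)\leq h-c|\omega|^2$ on $U$, for some $c>0$.

\section{Counting and proofs of theorems}\label{sec:proofs}

\subsection{Preliminaries}
Let $M$ be $Z$ or $Y$. We can write
\[
M(s,\omega)=\sum_{\alpha\in\Z^d}e^{2\pi\imath\,\omega\cdot\alpha}\int_0^\infty e^{-st}\diff m_\alpha(t),
\]
where $m_\alpha=\sum_{[c]=\alpha}\ell(c)\delta_{\ell(c)}$ for $Z$, and $m_\alpha=\sum_{[\gamma]=\alpha}\delta_{\dist(o,\gamma y)}$ for $Y$. We now invert both transforms. The argument is the standard one for local limit theorems; compare \cite{BaLe}.

\begin{proposition}\label{prop:tauber}
Let $K=r(0)(2\pi)^{-d/2}(\det\Sigma)^{-1/2}$. As $T\to\infty$, uniformly in $\alpha\in\Z^d$,
\[
m_\alpha([0,T])=\frac{Ke^{hT}}{hT^{d/2}}\big(\Phi_T(\alpha)+o(1)\big).
\]
\end{proposition}
\begin{proof}
Fix a strictly positive Schwartz function $\phi_*$ on $\R$ whose Fourier transform has compact support. For instance, one can convolve a Gaussian with the squared modulus of a non-zero function whose Fourier transform is smooth and compactly supported. For $\zeta\in\R$, let $\phi(u)=e^{\imath\zeta u}\phi_*(u)$, and write $\phi(u)=\int\hat\phi(b)e^{-\imath bu}\diff b$ with $\hat\phi\in C_c^\infty(\R)$.

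For $0<\epsilon\leq1$, Fubini's theorem gives
\[
\int\phi(t-T)e^{-(h+\epsilon)t}\diff m_\alpha(t)=\int_{\T^d}e^{-2\pi\imath\,\omega\cdot\alpha}\int_\R\hat\phi(b)e^{\imath bT}M(h+\epsilon+\imath b,\omega)\diff b\diff\omega.
\]
We integrate by parts in $b$. By Proposition \ref{prop:pole}, the remainder \eqref{eq:remainder} contributes $O(T^{-d-1})$, uniformly in $\epsilon$ and $\alpha$. The polar part is the Laplace transform of $r(\omega)e^{s(\omega)t}\diff t$ on $[0,\infty)$. Let $\epsilon\downarrow0$, using monotone convergence for $\zeta=0$ and then dominated convergence for all $\zeta$. We obtain, for $T\geq1$,
\begin{equation}\label{eq:smoothed}
\int\phi(t-T)e^{-ht}\diff m_\alpha(t)=\int_0^\infty\phi(t-T)\,p_t(\alpha)\diff t+O(T^{-d-1}),
\end{equation}
where
\[
p_t(\alpha)=\int_Ur(\omega)\,e^{-2\pi\imath\,\omega\cdot\alpha+(s(\omega)-h)t}\diff\omega.
\]
Rescale $\omega$ by $t^{-1/2}$. Proposition \ref{prop:hessian}, dominated convergence and the Fourier transform of the Gaussian give
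\begin{equation}\label{eq:gauss}
|p_t(\alpha)|\leq C(1+t)^{-d/2},\qquad\lim_{t\to\infty}\ \sup_\alpha\big|t^{d/2}p_t(\alpha)-K\Phi_t(\alpha)\big|=0.
\end{equation}
In particular, \eqref{eq:smoothed} with $\zeta=0$ implies
\begin{equation}\label{eq:upper}
m_\alpha([t,t+1])\leq Ce^{ht}(1+t)^{-d/2}\qquad\text{for all }t\geq0\text{ and }\alpha\in\Z^d.
\end{equation}

It suffices to prove the proposition along sequences $T_j\to\infty$ and $\alpha_j\in\Z^d$ for which $\Phi_{T_j}(\alpha_j)$ converges, say to $\Phi$. Then $\Phi_{T_j+u}(\alpha_j)\to\Phi$ for every fixed $u$. Let $n_j$ be the measure $T_j^{d/2}e^{-ht}\diff m_{\alpha_j}(t)$, written in the variable $u=t-T_j$. By \eqref{eq:smoothed}, \eqref{eq:gauss} and dominated convergence,
\[
\int e^{\imath\zeta u}\phi_*(u)\diff n_j(u)\longrightarrow K\Phi\int e^{\imath\zeta u}\phi_*(u)\diff u\qquad\text{for every }\zeta\in\R.
\]
By L\'evy's continuity theorem, the positive measures $\phi_*n_j$ converge weakly to $K\Phi\,\phi_*(u)\diff u$. Since $\phi_*>0$, for every $B>0$ we get
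\[
\int_{[-B,0]}e^{hu}\diff n_j(u)\longrightarrow K\Phi\,\frac{1-e^{-hB}}h.
\]
By \eqref{eq:upper}, the integral of $e^{hu}$ over $u<-B$ is at most $C\sum_{k\geq B}e^{-hk}(1+k)^{d/2}$, uniformly in $j$. Letting $B\to\infty$, we conclude that
\[
T_j^{d/2}e^{-hT_j}m_{\alpha_j}([0,T_j])=\int_{u\leq0}e^{hu}\diff n_j(u)\longrightarrow K\Phi/h.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}\label{sec:proofB}
The base point was arbitrary, so we take $o=x$. For $M=Y$ we have $m_\alpha([0,T])=\cO(x,y;T,\alpha)$. Proposition \ref{prop:tauber} gives the formula with $c(x,y)=r(0)/h>0$. This constant is determined by $Y(s,0)$, so it does not depend on the cover.

For $d=0$, the formula shows that the zero $h$ of $P$ is the exponential growth rate of the orbits of $\Gamma$. As $S$ is compact, this is the volume entropy. Finally, $\Sigma$ is determined by the series $Z$, so it does not depend on $x$ or $y$. \qed

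\subsection{Proof of Theorem \ref{thm:A}}\label{sec:proofA}
Take $M=Z$, so that $r(0)=1$. Let $\ell_0>0$ be the smallest length of a non-trivial class. For large $T$,
\[
\frac{m_\alpha([0,T])}T\leq\cN(T,\alpha)\leq\frac{m_\alpha([0,T])}{T-\sqrt T}+\frac{m_\alpha([0,T-\sqrt T])}{\ell_0}.
\]
By \eqref{eq:upper}, the last term is $O(e^{h(T-\sqrt T)})$, uniformly in $\alpha$. The theorem now follows from Proposition \ref{prop:tauber}. The last assertion is the case $d=2g$ with $\alpha$ fixed. \qed

\subsection{Proof of Theorem \ref{thm:C}}
The first assertion is Theorem \ref{thm:A} with $d=0$. For the second, let $\mathcal F\subset X$ be a bounded Borel fundamental domain for $\Gamma$. Then, with $d=0$,
\[
\vol B(x,T)=\int_{\mathcal F}\cO(x,y;T,0)\diff\vol(y).
\]
The integrand is at most $\cO(x,x;T+D,0)$, where $D=\sup_{y\in\mathcal F}\dist(x,y)$. By Theorem \ref{thm:B} and dominated convergence, $e^{-hT}\vol B(x,T)$ tends to $\int_{\mathcal F}c(x,y)\diff\vol(y)\in(0,\infty)$. \qed

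\appendix
\section{Estimates at finite distance}\label{sec:app}

We prove the bound used in Proposition \ref{prop:series} for the series $Y$, and we keep the notation $\rho(w)$ and $\xi_w$ introduced there. Its proof relies only on Section \ref{sec:renorm}.

\begin{proposition}\label{prop:app}
For every $a\in\cA$ and $n\geq1$,
\[
\sum_w|\rho(aw)-\rho(w)|\leq Cn,\qquad\sum_w\big|F_{o,\gamma_ao}(\gamma_{aw}y)-\tau(\xi_{aw})\big|\leq Cn,
\]
where both sums run over the words $w$ of length $n$ such that $aw$ is a word.
\end{proposition}
\begin{proof}
We start with a counting remark. Fix $R>0$ and a hyperbolic ray issued from $o$. Then
\begin{equation}\label{eq:nearray}
\#\{w:\ |w|=n,\ \gamma_wo\text{ is within hyperbolic distance }R\text{ of the ray}\}\leq C_R\,n.
\end{equation}
Indeed, these points lie in the $R$-neighbourhood of a segment of length $O(n)$, and each element of $\Gamma$ comes from at most $\#\cA$ words.

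\emph{The first sum.} Suppose that all words $w'$ with $\gamma_{w'}=\gamma_w$ have the same first letter $b$. By (B4), any word representing $\gamma_{aw}$ has the form $a'w'$, with $\gamma_{a'}=\gamma_a$ and $\gamma_{w'}=\gamma_w$. Then $\gamma_aI_b\subset I_a\cap I_{a'}$, so $a'=a$. Hence $w'\mapsto aw'$ is a bijection between the words representing $\gamma_w$ and those representing $\gamma_{aw}$, and $\rho(aw)=\rho(w)$.

Otherwise, by Lemma \ref{lem:distortion}, a ball of fixed radius around $\gamma_wo$ meets two hyperbolic rays from $o$ that end in different arcs of the partition. The endpoints of the rays from $o$ that meet a given ball form a connected set. So the ball meets one of the rays $[o,p_b)$, $b\in\cA$. By \eqref{eq:nearray}, this happens for $O(n)$ words. Since $0<\rho\leq1$, the first estimate follows.

\emph{The second sum.} Write $F=F_{o,\gamma_ao}$. For a word $u=aw$ of length $n+1$, put $z_u=\gamma_uy$. Both $F(z_u)$ and $\tau(\xi_u)$ are bounded in absolute value by $\dist(o,\gamma_ao)$. By integration in $t$, it suffices to show that, for each $t$, at most $Cn$ words $u$ have $t$ strictly between $F(z_u)$ and $\tau(\xi_u)$. We bound the size of
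\[
V=\{u:\ F(z_u)<t<\tau(\xi_u)\}.
\]
The opposite inequalities are treated in the same way, using the other half of (F2).

We may assume $\#V\geq4$. The points $\xi_u$ are distinct. Choose $u_1,u_2\in V$ so that each of the two open arcs bounded by $\xi_{u_1}$ and $\xi_{u_2}$ contains at least $\#V/2-2$ of the points $\xi_u$, $u\in V$. By (F2), two minimizing rays issued from $\gamma_ao$ form a path $\Upsilon$ from $\xi_{u_1}$ to $\xi_{u_2}$ inside $\{F>t\}$. By (M1), $\Upsilon$ stays within a uniformly bounded distance of $[o,\xi_{u_1})\cup[o,\xi_{u_2})$.

Call $u$ \emph{good} if $\gamma_uo$ is at hyperbolic distance more than $R$ from both of these rays, where $R$ is a large constant. By \eqref{eq:nearray}, all but $O(n)$ words are good. If $u$ is good, we can join $z_u$ to $\xi_u$ without meeting $\Upsilon$. To do so, move from $z_u$ to the ray $[o,\xi_u)$ along a path of bounded length, which is possible by Lemma \ref{lem:distortion}, and then follow that ray outwards. Along it, the hyperbolic distance to any other ray issued from $o$ is non-decreasing.

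Suppose that there are good words $u_3,u_4\in V$ with $\xi_{u_3}$ and $\xi_{u_4}$ in different arcs. By (F1), the points $z_{u_3}$ and $z_{u_4}$ are joined by a path in $\{F<t\}$, which misses $\Upsilon$. We would obtain a path from $\xi_{u_3}$ to $\xi_{u_4}$ that is disjoint from $\Upsilon$, although the endpoints are linked. This is impossible. So one of the two arcs contains no point $\xi_u$ with $u\in V$ good, and $\#V/2-2\leq Cn$.
\end{proof}

\end{document}
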